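\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\rr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\lo}{\mathfrak l}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\sL}{\mathsf L}
\newcommand{\sS}{\mathsf S}
\newcommand{\tp}{\tilde\phi}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dP}{\frac{\d p}{(2\pi)^3}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\numberwithin{equation}{section}

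\title[End point of the quasiparticle spectrum]{Rotons and the End Point of the
Quasiparticle Spectrum in Weakly Coupled Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the dynamic structure factor of the exact ground state of a
three-dimensional Bose gas, taking first the thermodynamic limit and then the
weak coupling limit. At kinematically stable momenta we show that it consists of
a single line, and that the first correction to its position is the one computed
perturbatively by Derezi\'nski and Pettinari. At twice the roton energy this
correction diverges. There we prove Pitaevskii's prediction of 1959: the line
bends into a plateau below the two-roton continuum and loses its weight
exponentially. The limiting spectral measure is explicit and, after rescaling,
independent of the potential.
\end{abstract}

\maketitle
\tableofcontents

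\section{Introduction}

In Bogoliubov's theory \cite{B47} the excitations of a Bose gas are independent
quasiparticles with the dispersion relation
\begin{equation}\label{dispe}
\omega(k)=\sqrt{\tfrac14|k|^4+\hat v(k)|k|^2}.
\end{equation}
Here $\hat v$ is the Fourier transform of the pair potential multiplied by the
density. For suitable $\hat v$ this curve has phonons, maxons, and a {\em roton
minimum} $\Delta$, after which it grows to infinity.

The curve measured in ${}^4\mathrm{He}$ does not grow to infinity. It flattens
near the energy $2\Delta$, fades, and disappears \cite{G21}. This was predicted
by Pitaevskii \cite{P59}. The density of two-roton states jumps at $2\Delta$, so
the self-energy has a logarithmic singularity there. However weak the coupling,
this singularity should keep the quasiparticle below the threshold. The effect is
absent from every finite order of perturbation theory.

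In this paper we derive the effect from the $N$-body Hamiltonian. There are two
obstacles.
\begin{enumerate}
\item The effect needs a continuum of two-roton states, hence a large volume.
In the thermodynamic limit the terms discarded by Bogoliubov are extensive and
there is no spectral gap.
\item The effect takes place in an energy window as small as the first
correction to \eqref{dispe}. In that window the quasiparticle and the roton pairs
mix with weights of order one.
\end{enumerate}

We use the weak coupling regime of Derezi\'nski and Pettinari \cite{DP}. On the
torus $\Lambda=(\rr/L\mathbb Z)^3$ consider $N$ bosons with the Hamiltonian
\begin{equation}\label{ham}
H^L=-\frac12\sum_{i=1}^N\Delta_i+\kappa\sum_{i<j}v^L(x_i-x_j),
\qquad n:=\frac N{L^3}=\frac1\kappa ,
\end{equation}
where $v^L$ is the periodization of $v$. The parameter $\nu$ of \cite{DP} equals
$\hat v(0)$; this normalization is reached by rescaling $v$ and $\kappa$.

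\begin{assump}\label{ass:v}\textbf{(Hypotheses on the potential)}
$\hat v=\hat w^2$, where $\hat w\in C_c^\infty(\rr^3)$ is real and radial, and
$\nu=\hat v(0)>0$.
\end{assump}

This assumption is in force throughout. Let $\Psi$ be the normalized ground state
of $H^L$ and $E^L$ its energy. Set $\ep=\sqrt\kappa$, and regard the density
fluctuation
\[
\phi=\ep\Big(\sum_{i=1}^N\delta_{x_i}-n\Big)
\]
as a periodic measure on $\rr^3$. Fix $f$ with $\|f\|_2=1$ and
$\hat f\in C_c^\infty$. The wave packet
$f_k(x)=\kappa^3f(\kappa^2x)\e^{\i k\cdot x}$ has momentum $k+O(\kappa^2)$. Let
$\sS_k^L$ be the spectral measure of $H^L-E^L$ in the vector $\phi(f_k)\Psi$. By
the $f$-sum rule, its first moment tends to $\frac12\|\nabla f_k\|_2^2$ as
$L\to\infty$. We denote by $\sS_k$ any vague limit point of $\sS_k^L$ on
$]0,\infty[$ as $L\to\infty$ {\em at fixed $\kappa$}. This is the {\em dynamic
structure factor}, the quantity measured by neutron scattering. In Bogoliubov's
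theory it is a point mass at $\omega(k)$ with the weight
\[
\sigma(k)=\frac{|k|^2}{2\omega(k)} .
\]

Let us sketch how we compute it.
\begin{enumerate}
\item We expand $\log\Psi$ formally in polynomials of $\phi$, to an arbitrary
order. The infrared cutoff is an arbitrarily high power of $\kappa$ and costs only
logarithms.
\item We prove that the expansion gives the true $\nabla\log\Psi$, in the mean
square per unit volume. The main point is a truncation of large density
fluctuations which changes the local energy in the favourable direction.
\item We obtain an effective Hamiltonian on a Fock space. It has no vacuum terms,
so its perturbation is not extensive.
\item We construct approximate resolvent vectors of this Hamiltonian. Near the
threshold they contain a pair of dressed rotons with norm of order one.
\end{enumerate}

\begin{defn}
A momentum $k\ne0$ is {\em stable} if $|\nabla\omega(k)|<\sqrt\nu$ and
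$\omega(q_1)+\omega(q_2)+\omega(q_3)>\omega(k)$ whenever $q_1+q_2+q_3=k$ and at
least two of the $q_i$ are nonzero.
\end{defn}

Let $\delta^\can(k)$ be the shift of the dispersion relation obtained in \cite{DP}
by formal perturbation theory. We recall it in \eqref{dcan}. Our first main
result identifies it with the shift of a true spectral line.

\begin{thm}\label{thm:line}
Let $k$ be stable. For every $\Phi\in C_c(\rr)$,
\[
\lim_{\kappa\to0}\int\Phi\Big(\frac{E-\omega(k)}\kappa\Big)\,\sS_k(\d E)
=\sigma(k)\,\Phi\big(\delta^\can(k)\big).
\]
\end{thm}

Now we describe the situation considered by Pitaevskii. We identify radial
functions with functions of $|k|$.

\begin{assump}\label{ass:rot}\textbf{(Two-roton threshold)}
There are $0<k_0<k_c<2k_0$ with the following properties.
\begin{enumerate}
\item[a)] $k_0$ is stable, $\omega'(k_0)=0$ and $\omega''(k_0)>0$. We set
$\Delta=\omega(k_0)$.
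\item[b)] $\omega(k_c)=2\Delta$ and $0<\omega'(k_c)<\sqrt\nu$.
\item[c)] If $|q_1+q_2+q_3|=k_c$, at least two of the $q_i$ are nonzero, and
$\sum\omega(q_i)\le2\Delta$, then one $q_i$ vanishes and the other two have length
$k_0$.
\item[d)] The decay amplitude $j(k_c;k_0,k_0)$, see \eqref{jk}, is nonzero.
\end{enumerate}
\end{assump}

Appendix \ref{app} gives examples. Set
\[
g=\frac{k_0^2\,j(k_c;k_0,k_0)^2}{4\pi k_c\,\omega''(k_0)},\qquad
\Delta_\kappa=\Delta+\kappa\delta^\can(k_0).
\]
By Theorem \ref{thm:line}, $\Delta_\kappa$ is the position of the roton line up to
$o(\kappa)$. Lemma \ref{lem:log} shows that perturbation theory breaks down at
$k_c$: for a real constant $\delta_*$,
\begin{equation}\label{logdiv}
\delta^\can(k)=g\log\big(2\Delta-\omega(k)\big)+\delta_*+o(1),
\qquad |k|\nearrow k_c .
\end{equation}
For $t\in\rr$ let $k_t$ be a momentum with length close to $k_c$ such that
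\begin{equation}\label{kt}
\omega(k_t)=2\Delta_\kappa-\kappa\delta_*+\kappa g\Big(\log\frac1{\kappa g}+t\Big).
\end{equation}
Our second main result describes the end of the spectrum.

\begin{thm}\label{thm:end}
Suppose that Assumption \ref{ass:rot} holds. Let $t\in\rr$ and let $x_t>0$ solve
$x_t\e^{x_t}=\e^{-t}$. For every $\Phi\in C_c(\rr)$,
\begin{multline}\label{law}
\lim_{\kappa\to0}\frac1{\sigma(k_c)}
\int\Phi\Big(\frac{E-2\Delta_\kappa}{\kappa g}\Big)\,\sS_{k_t}(\d E)\\
=\frac{x_t}{1+x_t}\,\Phi(-x_t)
+\int_0^\infty\frac{\Phi(x)\,\d x}{(t-x+\log x)^2+\pi^2}.
\end{multline}
\end{thm}

The right hand side is a probability measure which does not depend on the
potential. For every $t$ it has a sharp line {\em below} the two-roton threshold,
at the distance $\kappa gx_t$, although the Bogoliubov energy \eqref{kt} lies
{\em above} the threshold by about $\kappa g\log\frac1\kappa$. As $t\to+\infty$ we
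have $x_t\sim\e^{-t}$. Thus the line approaches the threshold exponentially fast
in the momentum, and its weight passes to the continuum at the same rate. This is
Pitaevskii's plateau. Since $\sigma\omega=\frac12|k|^2$, in both theorems the
limit exhausts the $f$-sum rule.

The theorems resolve energies up to $o(\kappa)$. They do not assert that $\sS_k$
has an exact atom at a fixed $\kappa$, and they give no lower bound on the whole
excitation spectrum. Theorem \ref{thm:line} covers small momenta if $\omega$ is
strictly concave near the origin. It does not cover phonons subject to Beliaev
damping, for which \cite{DP} computed the velocity.

The prediction behind \eqref{law} is due to Pitaevskii \cite{P59}; see
\cite{ZRS,Pi} for its later development. The underlying mechanism is that of the
Friedrichs model \cite{Fr}. Corrections to \eqref{dispe} go back to Beliaev
\cite{Be}. In the weak coupling regime they were analyzed within perturbation
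theory in \cite{DLN,DP0,DP}. The problem of describing quasiparticles in the
thermodynamic limit is discussed in \cite{CDZ}.

Rigorous results on the excitation spectrum are known in the mean-field limit
\cite{S}, where there is an expansion to all orders \cite{BPS}, in boxes which
grow slowly with the density \cite{DN}, and in the Gross--Pitaevskii limit
\cite{BBCS}. They concern discrete eigenvalues. In the thermodynamic limit,
Bogoliubov's predictions have been proved for the ground state energy
\cite{GS,FS}, and recent preprints prove condensation and the depletion formula
for the dilute gas \cite{O1,O2}. We know of no previous derivation of the end
point from a many-body Hamiltonian.

Several of our tools are classical. The expansion in $\phi$ is the method of
collective variables of Bogoliubov and Zubarev \cite{BZ}; see also \cite{Fe}. The
lower bound on the energy is of Barta's type \cite{Ba}. Wick polynomials of a
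non-Gaussian field are explained in \cite{LM}, and the passage from periodic to
localized trial states is as in \cite{BCS}.

The paper is organized as follows. Section \ref{sec:eff} constructs the effective
Hamiltonian and states its relation to $H^L$. Section \ref{sec:comp} computes its
first vertices, the energy shift, and the threshold singularity. Section
\ref{sec:tail} controls large density fluctuations and justifies the effective
Hamiltonian. Section \ref{sec:res} proves Theorems \ref{thm:line} and
\ref{thm:end}.

\section{Effective Hamiltonian in collective variables}\label{sec:eff}

\subsection{Ground state representation}
Fourier multipliers, their symbols and their convolution kernels are denoted by
the same letter, and $\|a\|_1$ is the $L^1$ norm of the kernel. Periodic functions
are integrated over $\Lambda$, and $\langle\cdot,\cdot\rangle$ is the
corresponding pairing. We add a constant to $H^L$ so that the interaction becomes
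$V=\frac12\langle\phi,v\phi\rangle\ge0$.

The ground state is positive, smooth and translation invariant. It also minimizes
the energy among functions without permutation symmetry. Write $\Psi=\e^{-U}$ and
let $\E$ be the expectation with respect to $\Psi^2$. Then $H^L-E^L$ is unitarily
equivalent to the operator
\[
\sL=\sum_i\big(-\tfrac12\Delta_i+\nabla_iU\cdot\nabla_i\big)
\quad\text{on }L^2(\Psi^2),
\]
and $\e^{-t\sL}$ is a symmetric Markov semigroup.

Let $\delta F(x)$ denote the functional derivative of $F(\phi)$. For a vector
field $b(x)$ depending on $\phi$ put
$\tau_b(x)=\nabla_y\cdot\frac{\delta b(x)}{\delta\phi(y)}\big|_{y=x}$. We have
\begin{equation}\label{chain}
\begin{gathered}
\nabla_iF=\ep\nabla\delta F(x_i),\qquad
\ep^2\sum_iX(x_i)=\int(1+\ep\phi)X,\\
\ep\sum_i\nabla_i\cdot\big[b(x_i)\big]=\int\phi\dv b+\int(1+\ep\phi)\tau_b .
\end{gathered}
\end{equation}
Expanding the square and integrating by parts we obtain, for every $C^1$ field $b$,
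\begin{gather}
E^L=\E\,W(b)+\tfrac12\E\sum_i|\nabla_iU-\ep b(x_i)|^2,\label{barta}\\
W(b):=\tfrac12\langle\phi,v\phi\rangle+\tfrac12\int\phi\dv b
+\tfrac12\int(1+\ep\phi)\big(\tau_b-|b|^2\big).\label{W}
\end{gather}

\subsection{Infrared regularization}
Let $\gamma\ge2$ be an integer, to be chosen large in Subsection \ref{sec:proofs}.
Set
\[
m=\kappa^\gamma,\qquad J=10\gamma,\qquad M=\kappa^{-1/100}.
\]
All estimates hold for small $\kappa$ and, given $\kappa$ and the kernels under
consideration, for large $L$. We use three conventions.
\begin{itemize}
\item Constants in $\lesssim$ and $O(\cdot)$ may depend on $\gamma$, but not on
$\kappa$ or $L$. The word ``fixed'' has the same meaning. {\em Band-limited} means
that the Fourier transform is supported in a fixed ball.
\item $\lo$ denotes a fixed power of $\log\frac1\kappa$, which may change from
line to line.
\item $A\preceq B$ means $A\le\kappa^{-C}B$ with $C$ {\em independent of
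$\gamma$}.
\end{itemize}
A {\em cutoff} is a fixed radial multiplier $\eta\in C_c^\infty$ with
$0\le\eta\le1$, equal to $1$ on the unit ball.

Let $u\ge0$ solve $|k|^2u^2+(|k|^2+m)u=\hat v$. With
$Q=(|k|^2+m)^2+4|k|^2\hat v$,
\[
u=\frac{2\hat v}{\sqrt Q+|k|^2+m},\qquad
\omega_m:=|k|^2\big(u+\tfrac12\big)=\frac{\sqrt Q-m}2,\qquad
\sigma_m:=\frac{|k|^2}{\sqrt Q}.
\]
Thus $\omega_m\ge\frac12|k|^2$, $|\omega_m-\omega|\le m$ and $\sigma_m\le1$. By
$\sqrt u$ we mean the smooth square root with the sign of $\hat w$. We put
$P_t=\e^{-t\omega_m}$.

A {\em symbol of order $d$} is a function with
$|\partial^\alpha a|\lesssim(|k|+m)^{d-|\alpha|}$ on bounded sets. On such sets
$Q\asymp(|k|+m)^2$. Hence $u$ and $\sqrt u$ have orders $-1$ and $-\frac12$, and
\begin{equation}\label{size}
u+\tfrac12\asymp(|k|+m)^{-1}\asymp(2\omega_m+m)^{-1}.
\end{equation}

\begin{lemma}\label{lem:ker}
A symbol of order $0$ with a fixed compact support satisfies $\|a\|_1\le\lo$.
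For a cutoff $\eta$ and $T=m^{-1}\log^2m$,
\[
\|\eta P_t\|_1\lesssim1,\qquad
\int_0^\infty\e^{-mt}\|\nabla\eta P_t\|_1\d t
+\int_0^T\|\nabla\eta P_t\|_1\d t\le\lo .
\]
\end{lemma}
\begin{proof}
Use a smooth dyadic partition of unity $\chi_\lambda$, supported in
$|k|\asymp\lambda$. The part of $a$ with $|k|\lesssim m$, and each of the
$O(\log\frac1m)$ remaining parts, has norm $O(1)$ by scaling. On the support of
$\chi_\lambda$ we have $\omega_m\asymp\omega_\lambda:=\lambda^2/(\lambda+m)$ and
$|\partial^\alpha\omega_m|\lesssim\omega_\lambda\lambda^{-|\alpha|}$. Therefore
$\|\chi_\lambda P_t\|_1\lesssim\e^{-ct\omega_\lambda}$, and
$\|\chi_\lambda(P_t-1)\|_1\lesssim t\omega_\lambda$ if $t\omega_\lambda\le1$.
Summing the first bound over $t\omega_\lambda>1$ and the second over
$t\omega_\lambda\le1$ gives $\|\eta P_t\|_1\lesssim1$. Both integrals are
$\lesssim\sum_{\lambda\lesssim1}\lambda\min(T,\omega_\lambda^{-1})\le\lo$.
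\end{proof}

\subsection{Expansion of the ground state}
\begin{defn}
A {\em tame polynomial} is a scalar or vector field of fixed degree,
\[
O(x)=\sum_r\int K_r(y_1,\dots,y_r)\,\phi(x-y_1)\cdots\phi(x-y_r)\,\d y ,
\]
whose kernels on $\rr^{3r}$ are band-limited and independent of $L$, with
$\|K_r\|_1\le\lo$ and $|\partial^\alpha\hat K_r|\lesssim m^{-C_\alpha}$ for all
$\alpha$.
\end{defn}

The field $\nabla u\phi$ is tame. Products and gradients of tame polynomials are
tame. If $b$ is tame, then so is $\tau_b$ computed on $\rr^3$. Indeed, for
band-limited functions the $L^1$ norm controls the supremum and the derivatives
(Bernstein's inequality). On the torus, periodic images change the kernels of
$\tau_b$ by $O(m^{-C}/L)$ in $L^1$.

Let $\d\Gamma(\omega_m)$ multiply the Fourier transform of each kernel by
$\sum\omega_m(q_i)$. If $O$ is tame, then
\begin{equation}\label{inv}
F(\phi)=\int_0^\infty\e^{-mt}\int O(x;P_t\phi)\,\d x\,\d t
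\end{equation}
solves $(\d\Gamma(\omega_m)+m)F=\int O$. The field $\nabla\delta F$ is again tame,
because the gradient falls on one factor $P_t$ and Lemma \ref{lem:ker} applies.

\begin{prop}\label{prop:S}
There are a constant $e$, independent of $L$, and
$S=\sum_{j=0}^J\ep^jS_j$ with $S_0=\frac12\langle\phi,u\phi\rangle$, such that
$S_j$ has degree at most $j+2$ and parity $(-1)^j$, and $\nabla\delta S_j$ is tame.
If $L$ exceeds a fixed power of $1/m$, then for all real periodic $\psi$ with
$|\psi|\le2M^4$,
\begin{align}
\big|W(\nabla\delta S)(\psi)-eL^3-mS(\psi)\big|
&\le\kappa^{1/4}\Big|\int\psi\Big|+mL^3,\label{HJ}\\
|S(\psi)-S_0(\psi)|&\le\kappa^{1/4}\langle\psi,(u+1)\psi\rangle.\label{SS0}
\end{align}
\end{prop}
\begin{proof}
We solve $W(\nabla\delta S)=mS$ order by order, modulo constants and multiples of
$\int\phi$. At order zero this is the equation for $u$. With
$b_j=\nabla\delta S_j$, at order $j\ge1$ it reads
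\begin{equation}\label{rec}
(\d\Gamma(\omega_m)+m)S_j=\frac12\int\Big(\tau_{b_j}+\phi\tau_{b_{j-1}}
-\sum_{i=1}^{j-1}b_i\cdot b_{j-i}-\phi\sum_{i=0}^{j-1}b_i\cdot b_{j-1-i}\Big).
\end{equation}
The explicit $\phi$ is paired with band-limited fields, so we may insert a cutoff
in it. The term $\tau_{b_j}$ lowers the degree by two. Hence \eqref{inv} solves
\eqref{rec} from degree $j+2$ down to degree $2$.

The discarded constants add up to $eL^3$, and the discarded linear terms to
$O(\ep\lo)\int\psi$. The terms of order higher than $J$ are bounded by
$\lo M^8(\ep M^4)^{J+1}L^3$. Together with the bound on periodic images this gives
\eqref{HJ}. In \eqref{inv} estimate two factors in $L^2$ and the others in
$L^\infty$. For a large cutoff $\eta$ we get
$|S_j(\psi)|\le\lo M^{4j}\langle\psi,\eta^2(2\omega_m+m)^{-1}\psi\rangle$. Now
\eqref{size} gives \eqref{SS0}.
\end{proof}

We write $b'=\nabla\delta(S-S_0)$.

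\subsection{Wick polynomials and vertices}
From now on a {\em kernel} is a sequence $K=(K_r)_{r\ge0}$, of fixed length, of
symmetric band-limited functions $K_r\in L^1(\rr^{3r})$. It defines the polynomial
$\sum_r\phi^{\otimes r}(K_r)$. We use the norms
\[
\|K\|_2^2=\sum_r\|K_r\|_2^2,\qquad \nn K=\sum_rM^{4r}\|K_r\|_1 .
\]
Replacing $U$ by $S$ in $\sL$ and using \eqref{chain}, we obtain an operator on
such polynomials:
\[
\cL F=-\tfrac12\int_{\rr^3}\phi\,\Delta\delta F
+\int_{\rr^3}(1+\ep\phi)\big(\nabla\delta S\cdot\nabla\delta F
-\tfrac12\tau_{\nabla\delta F}\big).
\]
As power series in a test function $h$, $\cL\e^{\phi(h)}=\mathcal Q(h,\phi)\e^{\phi(h)}$,
where
\begin{equation}\label{Q}
\mathcal Q(h,\phi)=\phi(\omega_mh)+\int(b'+\ep\phi\nabla\delta S)\cdot\nabla h
-\tfrac12\int(1+\ep\phi)(\nabla h)^2 .
\end{equation}

Let $C(h)=\sum_{j=0}^J\ep^jC_j(h)$ be a translation invariant polynomial without
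terms of degree $0$ or $1$. Define the {\em Wick map} $\cJ$ from kernels to
polynomials by
\[
\sum_r\frac1{r!}\cJ(h^{\otimes r})=\e^{\phi(h)-C(h)} .
\]
On the right hand side, multiplication by $\phi(x)$ acts as
$D_x=\frac\delta{\delta h(x)}+\frac{\delta C}{\delta h(x)}$. So $\cL$ acts as
$\mathcal Q(h,D)$. Move all derivatives in $\mathcal Q(h,D)$ to the right. A term
of degree $r$ in $h$ with $s$ derivatives is a {\em vertex $r\to s$}. It acts on
kernels by annihilating $r$ variables and creating $s$ new ones, and it conserves
the total momentum. Always $r\ge1$.

We choose $C$ to remove the vertices with $s=0$, whose sum is $\mathcal Q(h,D)1$.
We require
\begin{equation}\label{vac}
\mathcal Q(h,D)1=-mC(h)+O(\ep^{J+1}).
\end{equation}
This gives $C_0=\frac12\int h\,\sigma_mh$. At order $j\ge1$ it expresses
$(\d\Gamma(\omega_m)+m)C_j$ through $C_0,\dots,C_{j-1}$. By \eqref{Q} each term of
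this expression contains a factor $\nabla h$. In particular the linear term
vanishes, and Lemma \ref{lem:ker} applies as it did to \eqref{inv}. By induction,
$C_j$ has degree at most $j+2$ and parity $(-1)^j$. After inserting arbitrary
cutoffs, its kernels have $L^1$ norm at most $\lo$, modulo translations. Here
contractions are bounded by Bernstein's inequality: the tame factors are
band-limited, so bounded incoming momenta force all momenta to be bounded.

The {\em effective Hamiltonian} is the finite sum of all vertices with $s\ge1$:
\[
\cH=\cH_0+\sum_{j\ge1}\ep^j\cH_j,\qquad \cH_0=\d\Gamma(\omega_m).
\]
The construction gives the following properties, for $j\ge1$.
\begin{enumerate}
\item[(H1)] $\cH_j$ consists of vertices $r\to s$ with $r,s\ge1$, $r+s\le j+2$ and
$r+s\equiv j$ modulo $2$.
\item[(H2)] For bounded incoming momenta, each vertex has bounded outgoing momenta
and a symbol bounded by $\lo$.
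\item[(H3)] Each vertex is a sum of terms consisting of a derivative in one
incoming variable, followed by an operator of norm at most $\lo$ on band-limited
$L^1$ kernels.
\item[(H4)] $\cJ$ and $\cJ^{-1}$ have norm at most $\lo$ for $\nn\cdot$. By
\eqref{vac}, $\nn{\cL\cJ K-\cJ\cH K}\preceq m\nn K$.
\end{enumerate}

We evaluate polynomials on a truncated field. Fix bounds on the degrees and
Fourier supports of the kernels to be used. Let $\eta$ be a cutoff equal to $1$ on
the Fourier supports of all polynomials which are built from these kernels and
from $S$, here and in Section \ref{sec:tail}. This is possible since the number of
operations is fixed. Let $\Theta$ be smooth, with $\Theta(y)=y$ for $|y|\le M^4$,
$|\Theta|\le2M^4$, $0\le\Theta'\le1$ and $|\Theta''|\le1$. Set
\[
\tp=\Theta(\eta\phi),\qquad F_K=(\cJ K)(\tp)\in L^2(\Psi^2).
\]
The following theorem is proved in Section \ref{sec:tail}.

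\begin{thm}\label{thm:eff}
For kernels $K,K'$ we have
\begin{equation}\label{intert}
\big\|(1+\sL)^{-1}(\sL F_K-F_{\cH K})\big\|\preceq m^{1/4}\nn K .
\end{equation}
Moreover, up to an error $\preceq m^{1/6}\nn K\,\nn{K'}$,
\begin{equation}\label{gram}
(F_K|F_{K'})=\sum_rr!\,(K_r|\sigma_m^{\otimes r}K'_r)
+O\big(\kappa^{1/4}\|K\|_2\|K'\|_2\big).
\end{equation}
Finally, for a kernel $h$ of pure degree one,
\begin{equation}\label{lin}
\big\|\sL^{1/2}(F_h-\phi(h))\big\|\preceq m^{1/2}\|h\|_1 .
\end{equation}
\end{thm}

\section{Computing perturbative corrections}\label{sec:comp}

In this section $k=p+q$, and $k$ stays in a compact subset of $\rr^3\setminus\{0\}$.
Subscripts $k,p,q$ denote arguments.

\subsection{Vertices of the first two orders}
By (H1), $\cH_1=\cH_++\cH_-$, where $\cH_+$ is of type $1\to2$ and $\cH_-$ of type
$2\to1$. On kernels of degree one, $\cH_2$ is the sum of a multiplier $a_0(k)$ and
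of a vertex $\cH_{++}$ of type $1\to3$.

By \eqref{rec}, $S_1$ is cubic with the symbol $\frac16A$, where
\[
A=\frac{p\cdot q\,u_pu_q-k\cdot p\,u_ku_p-k\cdot q\,u_ku_q}
{\omega_m(k)+\omega_m(p)+\omega_m(q)+m}.
\]
The term of order $\ep$ in \eqref{Q} is
$\int(\nabla\delta S_1+\phi\nabla u\phi)\cdot\nabla h-\frac12\int\phi(\nabla h)^2$.
Hence $\cH_+$ maps the momentum $k$ to the two-particle function $\frac12a_+$, and
$\cH_-\psi=\int a_-\psi\,\dP$, with
\begin{align*}
a_+(k;p,q)&=|k|^2A+k\cdot p\,u_p+k\cdot q\,u_q,\\
a_-(k;p,q)&=p\cdot q+\sigma_m(q)\,a_+(p;-q,k)+\sigma_m(p)\,a_+(q;-p,k).
\end{align*}
Note that $|a_+|\lesssim|k|$ for all bounded $k$, including small ones.

The multiplier $a_0$ is obtained from
$\int(\nabla\delta S_2+\phi\nabla\delta S_1)\cdot\nabla h$ by keeping one field and
contracting the others with the covariance $\sigma_m$. The second term gives
$\int k\cdot p\,\sigma_qA\,\dP$. The first gives $|k|^2\bar U$, where
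$\bar U=U_2(k)+\frac12\int\sigma_pU_4(k,-k,p,-p)\dP$ and $\frac12U_2$,
$\frac1{24}U_4$ are the symbols of $S_2$. Here we have dropped the index $m$.

Apply the same contraction to the second derivative of \eqref{rec} with $j=2$.
Since $\sigma_m(2\omega_m+m)=|p|^2$, the left hand side minus the term
$\tau_{b_2}$ becomes $(2\omega_m(k)+m)\bar U+O(m\lo)$. The remaining terms are
$\int(\frac12\phi\tau_{b_1}-\frac12|b_1|^2-\phi\,b_0\cdot b_1)$, and they give
\[
\int\Big(-p\cdot q\,A-|p|^2\sigma_qA^2
+2\sigma_qA\,(p\cdot q\,u_q-k\cdot p\,u_k)\Big)\dP .
\]

All these integrands, and $a_+a_-$, are bounded and supported in a bounded set of
$p$, uniformly in $m$. They are smooth in $(m,k,p)$ up to $m=0$ where $p,q\neq0$.
So we can pass to $m=0$, which we do in the next subsection. Then
$2\sigma u=1-\sigma$, and we obtain
\begin{equation}\label{a0}
a_0(k)=\int\sigma_k\sigma_q|p|^2A(1-A)\dP .
\end{equation}

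\subsection{Real energy shift}
Set $\Pi=\sigma_k\sigma_p\sigma_q$ and $\Omega_\pm=\omega_p+\omega_q\pm\omega_k$.
The Bogoliubov coefficients are given by $c_k\mp s_k=\sigma_k^{\pm1/2}$, and
$2\hat v\sigma=\omega(1-\sigma^2)$. In these variables the two cubic amplitudes of
\cite[Sect.~3.2]{DP} are
\begin{equation}\label{jk}
\begin{aligned}
4\sqrt\Pi\,j(k;p,q)={}&-\omega_k(1-\sigma_k^2)(1-\sigma_p\sigma_q)
+\omega_p(1-\sigma_p^2)(1+\sigma_k\sigma_q)\\
&+\omega_q(1-\sigma_q^2)(1+\sigma_k\sigma_p),\\
4\sqrt\Pi\,\varkappa(k,p,q)={}&-\sum_{\rm cyclic}
\omega_k(1-\sigma_k^2)(1-\sigma_p\sigma_q).
\end{aligned}
\end{equation}
For stable $k$ the shift of \cite{DP} is
\begin{equation}\label{dcan}
\delta^\can(k)=\int(I_3+I_4)\dP,\qquad
I_3=-\frac{j^2}{2\Omega_-}-\frac{\varkappa^2}{2\Omega_+},
\end{equation}
where the Hellmann--Feynman integrand is
\[
I_4=\sigma_k^{-1}c_ps_p\hat v_p-\sigma_k\hat v_ks_p^2
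+\big((c_k^2+s_k^2)s_p^2+2c_ks_kc_ps_p\big)(\hat v_q-\hat v_p).
\]

\begin{prop}\label{prop:shift}
For stable $k$ and $m=0$,
\[
a_0(k)-\frac12\int\frac{a_+a_-}{\Omega_-}\dP=\delta^\can(k).
\]
\end{prop}
\begin{proof}
We express all scalar products through $|k|^2=2\omega_k\sigma_k$ and the same
relations for $p,q$. Put
\[
X=\sigma_q\,k\cdot p+\sigma_p\,k\cdot q,\qquad
B=\sigma_k\,p\cdot q-X-\tfrac12\Pi\big(|k|^2+|p|^2+|q|^2\big).
\]
Inserting $u=(1-\sigma)/2\sigma$ we find
\[
A=\frac12+\frac B{4\Pi\Omega_+},\qquad
2\sigma_p\sigma_qa_+=\frac{\omega_kB}{\Omega_+}+X,\qquad
2\sigma_ka_-=\frac{(\omega_p+\omega_q)B}{\Omega_+}+X .
\]
Symmetrize \eqref{a0} in $p,q$. The left hand side of the proposition becomes the
integral of
\[
I=\frac{\Pi(\omega_p+\omega_q)}4-\frac{(B+2X)^2}{32\Pi\Omega_-}
-\frac{B^2}{32\Pi\Omega_+}.
\]
Let $y=\sigma_p\sigma_q$. Comparing the coefficients of
$\omega_k,\omega_p,\omega_q$ in \eqref{jk} gives
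\begin{equation}\label{jB}
\begin{aligned}
4\sqrt\Pi\,j&=B+2X+\Omega_-\big(\sigma_k(\sigma_p+\sigma_q)+1-y\big),\\
4\sqrt\Pi\,\varkappa&=B+\Omega_+\big(\sigma_k(\sigma_p+\sigma_q)-1+y\big).
\end{aligned}
\end{equation}
Hence the energy denominators cancel in $I-I_3$. What remains is
$R(p,q)+R(q,p)$, where
\[
R(p,q)=\frac{\sigma_k|k|^2(1-\sigma_p^2)}{16\sigma_p}
+\frac{\omega_p}{16y}\Big[\sigma_k(\sigma_q-\sigma_p)(\sigma_p+\sigma_q+2\sigma_py)
+\frac{(1-y)(1+y-2\sigma_p^2)}{\sigma_k}\Big].
\]
Now use $s_p^2=(1-\sigma_p)^2/4\sigma_p$ and $c_ps_p=(1-\sigma_p^2)/4\sigma_p$.
Comparing the same three coefficients shows that $R(p,q)+R(q,p)$ is the symmetric
part of
\[
I_4+k\cdot p\,\Big(\frac{s_p^2}{2\sigma_k}-\frac{\sigma_ks_p^2}2
+\sigma_kc_ps_p\Big).
\]
The added term is integrable and odd in $p$, so its integral vanishes.
\end{proof}

By \eqref{jB} and the formulas for $a_\pm$ we also have
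\begin{equation}\label{shell}
a_+a_-=j^2\qquad\text{if }m=0\text{ and }\Omega_-=0 .
\end{equation}

\subsection{The two-roton threshold}
We first bound the energy denominators. Consider two or three bounded momenta $q_i$
with sum $k$. If $k$ is close to a stable momentum, then
\begin{equation}\label{soft}
\sum\omega(q_i)-\omega(k)\gtrsim\sum|q_i|-\max|q_i| .
\end{equation}
When the right hand side is small, this follows from $\omega(q)\sim\sqrt\nu|q|$
and $|\nabla\omega(k)|<\sqrt\nu$. Otherwise it follows by compactness.

Now let $|k|$ be close to $k_c$. The bound \eqref{soft} still holds when its right
hand side is small. If $|q_1|,|q_2|$ are close to $k_0$ and $q_3$ is small, then
\begin{equation}\label{thr}
\sum\omega(q_i)-2\Delta\gtrsim(|q_1|-k_0)^2+(|q_2|-k_0)^2+|q_3| .
\end{equation}
Outside these regions and their permutations, $\sum\omega(q_i)-2\Delta\gtrsim1$ by
Assumption \ref{ass:rot}\,c). In particular, momenta slightly below $k_c$ are
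stable. We will combine these bounds with the elementary inequality
\begin{equation}\label{elem}
|E-z|\ge\lo^{-1}(E+\kappa)\qquad
\text{if }E\ge0,\quad|z|\le\kappa\lo,\quad\operatorname{Im}z\gtrsim\kappa .
\end{equation}

\begin{lemma}\label{lem:log}
Under Assumption \ref{ass:rot} there is $\delta_*\in\rr$ such that \eqref{logdiv}
holds. For fixed $\zeta$ with $\operatorname{Im}\zeta>0$, for $m=\kappa^\gamma$,
and uniformly in $\big||k|-k_c\big|\le\kappa\lo$,
\[
a_0(k)-\frac12\int\frac{a_+a_-}{\omega_m(p)+\omega_m(q)-2\Delta-\kappa g\zeta}\dP
=g\log(-\kappa g\zeta)+\delta_*+o(1),
\]
with the principal branch of the logarithm.
\end{lemma}
\begin{proof}
Let $\chi(p,q)$ be smooth and symmetric, depend only on $|p|,|q|$, be supported
near $|p|=|q|=k_0$, and equal $1$ in a smaller neighbourhood. Consider first the
part of the integral with $1-\chi$. By \eqref{soft} and \eqref{elem}, the region
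$\min(|p|,|q|)\le\sqrt\kappa$ contributes $O(\kappa\lo)$. On the rest the integrand
is $\lesssim|p|^{-1}+|q|^{-1}$. So this part converges to a real constant, and so
does $a_0(k)$.

In the part with $\chi$ we may set $m=0$, with an error $O(m\lo/\kappa)$. Since
$0<k_c<2k_0$, we may use $|p|,|q|$ as coordinates, with the measure
$2\pi|p||q||k|^{-1}\d|p|\,\d|q|$. In Morse coordinates $x\in\rr^2$ we have
$\omega_p+\omega_q-2\Delta=|x|^2$, and the Jacobian at $x=0$ is $2/\omega''(k_0)$.
With $w=-\kappa g\zeta$ this part becomes
\[
-\frac1\pi\int\frac{\varphi_k(x)\,\d x}{|x|^2+w}
=\varphi_k(0)\log w+\mathrm{const}+o(1).
\]
Here $\varphi_k(x)$ is real, compactly supported, and smooth in $(k,x)$. By
\eqref{shell}, $\varphi_k(0)=g+O(|k|-k_c)$. This proves the displayed formula. The
same computation with $w=2\Delta-\omega(k)>0$, together with Proposition
\ref{prop:shift}, gives \eqref{logdiv} with the same constant.
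\end{proof}

\section{Tail estimates}\label{sec:tail}

This section proves Theorem \ref{thm:eff}. The failure of the truncation is
measured by the field
\[
D=|\eta\phi-\tp|+\mathbf 1_{\{|\eta\phi|>M^4\}}.
\]
We will use that $1+\ep\phi$ is a positive measure. Fix an even function
$\vartheta\asymp(1+|x|)^{-4}$ with Fourier support in the unit ball. Every
band-limited $X$ satisfies $|X|\lesssim\vartheta*|X|$, even if its Fourier support
is larger than that of $\eta$. Since $\vartheta*\phi=\vartheta*\eta\phi$ and
$\ep M^4\le1$,
\begin{equation}\label{pos}
\int(1+\ep\phi)|X|\lesssim\int|X|\,(1+\ep\,\vartheta*D).
\end{equation}

\subsection{Lower bound on the local energy}
We want to use \eqref{barta} with a bounded field $b$ which is close to
$\nabla\delta S$ where $\phi$ is moderate. Introduce
\begin{gather*}
\cV=\nabla(u+\tfrac12)\phi,\qquad \mu=\frac{\sqrt u}{\sqrt{u+1/2}},\\
Y_1=\mu\cV,\qquad Y_2=\nabla\eta\phi,\qquad Y_3=\sqrt m\sqrt u\,\phi .
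\end{gather*}
The multiplier $\mu$ has order $0$ and satisfies $|\mu|\le1$. It is chosen so that
$\nabla u\phi=\mu Y_1$. Let $\theta(y)=|y|^{400\gamma}/(1+|y|^{400\gamma})$ and
\[
\theta_1=\theta(Y_1/M),\quad \theta_2=\theta(Y_2/M^3),\quad
y_1=\theta_1Y_1,\quad y_2=\theta_2\frac{Y_2}{|Y_2|}.
\]
We define
\begin{gather*}
\beta=\mu(Y_1-y_1)+b'(\tp),\qquad b=\beta-\eta y_2,\qquad
\tilde b=(\nabla\delta S)(\tp),\\
G=\theta_1|Y_1|^2+\theta_2|Y_2|+Y_3^2 .
\end{gather*}
Since $|Y_1-y_1|\le M$ and $|b'(\tp)|\le\ep M^8\lo$, we have $|\beta|+|b|\le M\lo$.

\begin{prop}\label{prop:low}
For every configuration of particles,
\[
eL^3+\tfrac14\int G-W(b)\preceq mL^3 .
\]
\end{prop}
\begin{proof}
{\em Step 1: $G$ controls the truncations.} Let $y_2'$ be the derivative of $y_2$
with respect to $Y_2$. Distinguishing whether $|Y_1|\ge M^{1/2}$ and whether
$|Y_2|\ge M^2$, we get
\begin{equation}\label{abs}
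\theta_1+|y_1|\lesssim M^{-1/2}G+m,\qquad |y_2|+|y_2'|\lesssim M^{-2}G+m .
\end{equation}
The symbol $|k|^2u(u+\frac12)+mu+|k|^2$ has order $0$ and is at least
$\frac12\hat v+|k|^2\gtrsim1$. Dividing by it, we write
$\eta\phi=\sum_{i=1}^3\alpha_iY_i$ with compactly supported symbols $\alpha_i$ of
order $0$. The parts of $Y_i$ where $|Y_i|\le M^3$ contribute at most
$M^3\lo\le\frac12M^4$. Where $|Y_i|>M^3$ we have $|Y_i|\le2G$. Therefore
\begin{equation}\label{DG}
\int D\le\lo\int G .
\end{equation}

{\em Step 2: the term $\eta y_2$.} By \eqref{W},
\[
W(b)-W(\beta)=\tfrac12\int\theta_2|Y_2|
+\int(1+\ep\phi)\Big(\beta\cdot\eta y_2-\tfrac12|\eta y_2|^2
-\tfrac12\tau_{\eta y_2}\Big).
\]
The bracket is band-limited and bounded by $M\lo$. By \eqref{pos} the last integral
is at most $M\lo\int(|y_2|+|y_2'|+\ep D)$ in absolute value. By Step 1 this is
$o(1)\int G$, up to an error $\preceq mL^3$. We call such terms negligible.

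{\em Step 3: the quadratic part.} Write $b'=b'(\tp)$. The equation for $u$ gives
\begin{gather*}
W(\beta)=\tfrac12\int Y_3^2+\int\big(Y_1\cdot y_1-\tfrac12|\mu y_1|^2\big)
+\int b'\cdot\mu y_1+\mathcal N,\\
\mathcal N=\int\Big(-\cV\cdot b'-\tfrac12|b'|^2+\tfrac12(1+\ep\phi)\tau_\beta
-\tfrac\ep2\phi|\beta|^2\Big).
\end{gather*}
Since $|\mu|\le1$, the second integral is at least $\frac12\int\theta_1|Y_1|^2$.
This is the favourable sign mentioned in the introduction. The third integral is
negligible.

{\em Step 4: the remaining part.} In the same way
$W(\nabla\delta S)(\tp)=mS_0(\tp)+\tilde{\mathcal N}$, where $\tilde{\mathcal N}$
is $\mathcal N$ with $\phi,\beta,\tau_\beta$ replaced by
$\tp,\tilde b,\tilde\tau:=\tau_{\nabla\delta S}(\tp)$.

The difference $\tau_\beta-\tilde\tau$ comes from the derivative of $y_1$ and from
$1-\Theta'$. It is band-limited, bounded by $\lo$, and has $L^1$ norm at most
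$\lo\int(\theta_1+\ep M^4D)$. We estimate its contribution by \eqref{pos}. In all
other terms $\phi$ may be replaced by $\eta\phi$, and
\begin{equation}\label{bb}
\beta-\tilde b=\nabla u(\eta\phi-\tp)-\mu y_1,\qquad |\tilde b|\le M^4\lo .
\end{equation}
Hence
$|\mathcal N-\tilde{\mathcal N}|\le\lo\int\big(\theta_1+\ep M^8(D+|y_1|)\big)$,
which is negligible.

We have $|\int\tp|\le\int D$, because $\int\phi=0$. So by \eqref{HJ},
$\tilde{\mathcal N}$ equals $eL^3+m(S-S_0)(\tp)$ up to negligible terms. Next, write
$\langle\tp,u\tp\rangle=\langle\tp,u\phi\rangle+\langle u\tp,\tp-\eta\phi\rangle$.
The Cauchy--Schwarz inequality and $\|mu\|_1\le\lo$ give
\begin{equation}\label{IR}
m\langle\tp,u\tp\rangle\le\int Y_3^2+M^4\lo\int D .
\end{equation}
By \eqref{SS0}, $m(S-S_0)(\tp)$ is negligible as well. Altogether
$W(b)\ge eL^3+\frac12\int G$ up to negligible terms.
\end{proof}

\subsection{Upper bound on the ground state energy}
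\begin{prop}\label{prop:up}
$E^L/L^3-e\preceq m$.
\end{prop}
\begin{proof}
{\em Step 1: a torus of polynomial size.} Let $\ell$ be comparable to a large fixed
power of $1/m$, with $n\ell^3\in\mathbb N$. On the torus of side $\ell$ start the
particles independently and uniformly. Let them follow
\[
\d x_i=\alpha_i\,\d t+\d B_i,\qquad \alpha_i=-\mathbf 1_{t<t_*}\nabla_iS,
\]
where $B_i$ are independent Brownian motions. Here $t_*$ is the minimum of
$T=m^{-1}\log^2m$ and the first time at which $\|\eta\phi\|_\infty\ge M$. We claim
that $\mathbb P(t_*<T)$ is smaller than any power of $\kappa$.

Let $\eta_0=\eta$. Choose cutoffs $\eta_1,\eta_2$ so that $\eta_{i+1}=1$ on the sum
of the Fourier supports of $\eta_i$ and $\nabla\delta S$. For $t\le t_*$ and
$i=0,1$, the formulas of It\^o and Duhamel give
\begin{equation}\label{duh}
\eta_i\phi_t=\eta_iP_t\phi_0+Z^i_t
+\int_0^t\eta_iP_{t-s}\dv\big(b'+\ep(\eta_{i+1}\phi_s)\nabla\delta S\big)\d s,
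\end{equation}
where
$Z_t^i(x)=\ep\sum_l\int_0^{t\wedge t_*}(\nabla\eta_iP_{t-s})(x_l-x)\cdot\d B_l$,
with periodized kernels. By \eqref{pos} the bracket of this stochastic integral is
\[
\lesssim\int_0^\infty\|\nabla\eta_iP_s\|_2^2\,\d s
=\ell^{-3}\sum_{k\ne0}\frac{|k|^2\eta_i^2}{2\omega_m}\lesssim1 .
\]
For its increments the same computation gives $|t-t'|+|x-x'|^2$ when
$|t-t'|\le1$. By the Burkholder inequality and Kolmogorov's criterion, the supremum
of $Z^i$ over a unit space-time cube has bounded moments of all orders. The same
holds for $\eta_iP_t\phi_0$ by Rosenthal's inequality. There are polynomially many
cubes. So both terms are bounded by $M^{1/2}$ for all $x$ and $t\le T$, except on an
event smaller than any power of $\kappa$.

Outside this event $t_*>0$. For $t\le t_*$, positivity gives
$\|\eta_2\phi_t\|_\infty\lesssim1/\ep$. Then \eqref{duh} and Lemma \ref{lem:ker}
give first $\|\eta_1\phi_t\|_\infty\le M\lo$, and next
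$\|\eta\phi_t\|_\infty\le2M^{1/2}+\ep M^2\lo<M$. This proves the claim.

The normalized constant function has expectation at most $\e^{-tE^\ell}$ in
$\e^{-tH^\ell}$. The Feynman--Kac formula, Girsanov's theorem and Jensen's
inequality therefore give
$tE^\ell\le\mathbf E\int_0^t(V+\frac12|\alpha|^2)\d s$, where $\mathbf E$ refers to
our process. Integrating against $m^2\e^{-mt}\d t$ we obtain
\[
E^\ell\le m\,\mathbf E\int_0^\infty\e^{-ms}\big(V+\tfrac12|\alpha|^2\big)\d s .
\]
By It\^o's formula, the expected integral up to $t_*$ equals
\[
\mathbf E\Big[S(\phi_0)-\e^{-mt_*}S(\phi_{t_*})
+\int_0^{t_*}\e^{-ms}\big(W(\nabla\delta S)-mS\big)\d s\Big].
\]
The suprema of $V$ and $|S|$ are polynomial in $1/\kappa$, while
$\mathbf E\,\e^{-mt_*}$ is smaller than any power of $\kappa$. By \eqref{SS0},
$\mathbf E\,S(\phi_0)\lesssim1+\sum_{k\ne0}(u+\eta^2)\lesssim\ell^3$. Thus
\eqref{HJ} yields $E^\ell/\ell^3\le e+O(m)$.

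{\em Step 2: large volumes.} Choose a smooth $\chi\ge0$ with bounded gradient, which
agrees with the indicator of a cube of side $\ell$ outside a boundary layer of
width $1$, and such that $\sum_{z\in\ell\mathbb Z^3}\chi(x-z)^2=1$. Multiply the
periodic ground state of Step 1 by $\prod_i\chi(x_i)$. We obtain a normalized state
on $\rr^3$ with density $n\chi^2$. Its kinetic energy has increased by
$\frac n2\|\nabla\chi\|_2^2\lesssim n\ell^2$.

Let $\rho_2(x-y)$ be the pair density of the periodic state. The variance of the
potential $\ep\sum_iw(x-x_i)$ in the new state, integrated over $x$, equals
\[
\ell^3v(0)+\kappa\iint\chi(x)^2\chi(x+y)^2\big(\rho_2(y)-n^2\big)v(y)\,\d x\,\d y .
\]
In the periodic state, $2\E V$ is given by the same expression with $v^\ell(0)$ in
place of $v(0)$ and $\ell^3$ in place of the integral over $x$. That integral is
$\ell^3+O(\ell^2(1+|y|))$.

The integral of $\rho_2$ over any unit ball is $O(n^2)$. To see this, bound the
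indicator of a ball by a nonnegative Schwartz function whose Fourier transform is
supported where $\hat w\ne0$, and use $\E V\le E^\ell\lesssim\ell^3$. So the two
expressions differ by $O(n\ell^2)$.

Place independent translates of this state at all $z\in\ell\mathbb Z^3$ for which
they fit into the cube of side $L$. Put the remaining $O(L^2)$ particles in the
product state with density $n(1-\sum_z\chi(\cdot-z)^2)$, whose square root is
Lipschitz. They contribute $O(L^2)$ to the energy at fixed $\kappa$. The total mean
density is $n$, so the expectation of $V$ is half the sum of the integrated
variances. Therefore $\limsup_LE^L/L^3\le E^\ell/\ell^3+O(n/\ell)$.
\end{proof}

Put $\xi_i=\nabla_iU-\ep b(x_i)$. By \eqref{barta}, the two propositions, and
translation invariance,
\begin{equation}\label{fisher}
L^{-3}\,\E\sum_i|\xi_i|^2+\E\,G(x)\preceq m .
\end{equation}
Using \eqref{abs}--\eqref{IR} we deduce
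\begin{equation}\label{tails}
\E\,D(x)+\E|b(x)-\tilde b(x)|\preceq m,\qquad
L^{-3}\,\E\langle\tp,u\tp\rangle\preceq1 .
\end{equation}

\subsection{Justification of the effective Hamiltonian}
\begin{lemma}\label{lem:L1}
$\E|\sL F_K-F_{\cH K}|\preceq m^{1/2}\nn K$.
\end{lemma}
\begin{proof}
Normalize $\nn K=1$ and put $F=\cJ K$. By (H4) it is enough to compare $\sL F_K$
with $(\cL F)(\tp)$. By \eqref{chain},
\[
\sL F_K=\ep\sum_i\xi_i\cdot\nabla\delta F_K(x_i)
+\int(1+\ep\phi)\Big(-\frac1{2\ep}\Delta\delta F_K
-\frac12\tau_{\nabla\delta F_K}+b\cdot\nabla\delta F_K\Big).
\]
Here $\delta F_K$ is the periodization of $\eta\big(\Theta'(\eta\phi)\,\delta F(\tp)\big)$.
Both $\nabla\delta F_K$ and the bracket are dominated by a deterministic function
with $L^1$ norm $\preceq1$. By \eqref{fisher}, translation invariance and the
Cauchy--Schwarz inequality, the first term has $L^1(\Psi^2)$ norm $\preceq m^{1/2}$.

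In the bracket replace $\Theta',\Theta'',b$ by $1,0,\tilde b$. The change $X$ is
band-limited and has a deterministic majorant as above. Each of its terms contains
a factor $1-\Theta'$, $\Theta''$ or $b-\tilde b$, so $\E\int|X|\preceq m$ by
\eqref{tails}. Then \eqref{pos} gives $\E\int(1+\ep\phi)|X|\preceq m$.

After this replacement the explicit $\phi$ can be changed to $\eta\phi$, and then to
$\tp$ at a cost $\preceq m$. The result is $(\cL F)(\tp)$, apart from the periodic
images in $\tau$. These vanish as $L\to\infty$, since the kernels are band-limited
and integrable.
\end{proof}

\begin{lemma}\label{lem:mean}
$|\E F_K-K_0|\preceq m^{1/6}\nn K$.
\end{lemma}
\begin{proof}
We may assume $K_0=0$ and $\nn K=1$. Let $m'=m^{1/3}$,
$\mathcal R=(\cH_0+m')^{-1}$ and $\mathcal T=(\cH-\cH_0)\mathcal R$. By (H1), (H3)
and Lemma \ref{lem:ker}, $\mathcal T$ has norm at most $\ep M^4\lo$ and produces no
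constant term. Put $K'=\sum_{i=0}^J(-\mathcal T)^iK$. Then
\[
\nn{(\cH+m')\mathcal RK'-K}\le m,\qquad \nn{\mathcal RK'}\lesssim1/m' .
\]
Since $\E\,\sL F=0$ for all $F$, Lemma \ref{lem:L1} gives, up to an error
$\preceq m^{1/6}$,
\begin{equation}\label{erg}
\E F_K=\int_0^\infty m'\e^{-m't}\,\E F_{\e^{-t\cH_0}K'}\,\d t .
\end{equation}

Times $t>1/m$ contribute less than $m$. Let $t\le1/m$. In the constant term of
$\cJ\e^{-t\cH_0}K'$ at least one factor $\e^{-t\omega_m(q)}$ is integrated over $q$.
So this term is $\preceq(1+t)^{-3/2}$. Every other term contains a factor
$\eta P_t\tp$. By \eqref{size}, $\eta^2P_t^2\lesssim(u+1)/t$. Hence
$\E|\eta P_t\tp(x)|^2\preceq1/t$ by \eqref{tails}. The integral in \eqref{erg} is
therefore $\preceq\sqrt{m'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
Apply $\int_0^1\e^{-t\sL}\d t$ to $\sL F_K-F_{\cH K}$. By Lemma \ref{lem:L1} the
result has $L^1$ norm $\preceq m^{1/2}\nn K$. It equals
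$(1-\e^{-\sL})F_K-\int_0^1\e^{-t\sL}F_{\cH K}\d t$, so its $L^\infty$ norm is
$\preceq\nn K$. Interpolation and
$\lambda^{-1}(1-\e^{-\lambda})\ge(1+\lambda)^{-1}$ give \eqref{intert}.

By Lemma \ref{lem:mean}, $(F_K|F_{K'})$ equals the constant term of
$\cJ^{-1}(\overline{\cJ K}\,\cJ K')$, up to the stated error. These constant terms
have the generating function
\[
\exp\big(C(h+h')-C(h)-C(h')\big).
\]
Thus we sum over partitions of the variables into blocks, each of which meets both
$K$ and $K'$. A block acts as an operator whose Fourier kernel is a symbol of $C$
times a delta function of the total momentum. All momenta are bounded, so by the
Cauchy--Schwarz inequality its norm on $L^2$ is $\lesssim$ the supremum of the
symbol. The terms containing only $C_0$ give the sum in \eqref{gram}. All others
carry a factor $\ep\lo$.

Finally, $\delta(\phi(h)-F_h)$ is the periodization of $\eta((1-\Theta')h)$. Hence
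\eqref{lin} follows from \eqref{chain}, \eqref{pos} and \eqref{tails}, as in Lemma
\ref{lem:L1}.
\end{proof}

\section{Estimates on the resolvent}\label{sec:res}

The operator $\cH$ conserves the total momentum. We work in the fiber over $k$,
that is, with the Fourier transforms of kernels restricted to $\sum q_i=k$. Let
$\|\cdot\|$ be the $L^2$ norm on the fiber and $e_k$ its unit vector of degree one.
By (H2) and the Cauchy--Schwarz inequality, every vertex has norm at most $\lo$ on
vectors with bounded momenta. Since $|\omega_m-\omega|\le m\le\kappa^2$, the bounds
\eqref{soft}--\eqref{elem} apply to the denominators below.

\subsection{Dressed quasiparticles}
In the fiber over $p$ let $\mathcal R_p=(\cH_0-\omega_m(p)-\i\kappa)^{-1}$. Define
\begin{gather*}
T_1e_p=-\mathcal R_p\cH_+e_p,\qquad
T_2e_p=-\mathcal R_p(\cH_{++}+\cH_+T_1)e_p,\\
\cD=1+\ep T_1+\ep^2T_2 .
\end{gather*}

\begin{lemma}\label{lem:dress}
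Let $p_*$ be stable. Uniformly for $p$ near $p_*$ we have
$\|T_1e_p\|+\|T_2e_p\|\le\lo$ and
\[
\big\|\big(\cH-\omega_m(p)-\kappa\delta_\kappa(p)\big)\cD e_p\big\|\le\ep^3\lo .
\]
Here $\delta_\kappa(p)$ is bounded, and tends to $\delta^\can(p_*)$ as
$\kappa\to0$ and $p\to p_*$.
\end{lemma}
\begin{proof}
Put $\varsigma=\sum_i(|q_i|+\kappa)^{-1}$. By \eqref{soft},
$|T_1e_p|\lesssim\varsigma$. When $\cH_+$ splits a momentum $q$, it produces a factor
$O(|q|)$. Hence $|(\cH_{++}+\cH_+T_1)e_p|\le\lo\varsigma$. The norm bounds follow
from \eqref{soft}, because $|q_1|^{-2}$ is locally integrable on $\rr^3$ and
$|q_1|^{-2}(|q_1|+|q_2|)^{-2}$ is locally integrable on $\rr^6$.

Expand $(\cH-\omega_m(p))\cD e_p$. The terms of order $\ep$, and the terms of order
$\ep^2$ and degree three, cancel up to $\i\kappa(\cD-1)e_p$. By (H1) the only other
term of order $\ep^2$ is $\delta_\kappa(p)e_p:=(a_0+\cH_-T_1)e_p$. Its bound and
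its limit follow from \eqref{soft}, dominated convergence, and Proposition
\ref{prop:shift}.
\end{proof}

\subsection{Dressed roton pairs}
\begin{lemma}\label{lem:pair}
Suppose that Assumption \ref{ass:rot} holds. Fix $t\in\rr$ and $\zeta$ with
$\operatorname{Im}\zeta>0$, and put $z=2\Delta_\kappa+\kappa g\zeta$. For
$k=k_t+O(\kappa^2)$ there is a vector $K(k)$ of degree at most $6$, with no constant
term and with component $e_k$ of degree one, such that uniformly in $k$
\[
\|K(k)\|\lesssim1,\qquad
\big\|(\cH-z)K(k)-\kappa g\big(t-\zeta+\log(-\zeta)\big)e_k\big\|=o(\kappa).
\]
\end{lemma}
\begin{proof}
Take $\chi$ from the proof of Lemma \ref{lem:log}, with a support so small that
Lemma \ref{lem:dress} applies to both momenta. Define
\[
\psi=-\ep(\cH_0-2\Delta-\kappa g\zeta)^{-1}\cH_+e_k,\qquad
\psi_1=\chi\psi,\qquad\psi_2=(1-\chi)\psi .
\]
In the Morse coordinates $|\psi_1|\lesssim\ep/(|x|^2+\kappa)$. Hence
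\begin{equation}\label{psi}
\|\psi_1\|\lesssim1,\qquad\int|\psi_1|\,\d p\le\ep\lo ,
\end{equation}
and the norm of $\psi_1$ outside any fixed neighbourhood of $x=0$ tends to zero. By
\eqref{soft} and \eqref{elem}, $|\psi_2|\le\ep\lo\varsigma$, so
$\|\psi_2\|\le\ep\lo$. We set
\[
K(k)=e_k+(\cD\otimes\cD)\psi_1+\psi_2+\ep^2\psi_3 ,
\]
where tensor products are symmetrized and $\psi_3$, of degree three, is chosen
below. For maps $\mathcal A,\mathcal B$ which conserve the momentum, Fubini's theorem
gives
\begin{equation}\label{tens}
\|(\mathcal A\otimes\mathcal B)\psi_1\|
\lesssim\|\psi_1\|\,\sup\|\mathcal Ae_p\|\,\sup\|\mathcal Be_q\| ,
\end{equation}
with the suprema taken over the support of $\chi$.

{\em The pair.} A vertex applied to $\cD e_p\otimes\cD e_q$ takes its incoming
variables either from one factor or from both. Vertices of the first kind are handled
by Lemma \ref{lem:dress} and \eqref{tens}. Up to $O(\ep^3\lo)$, they multiply
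$\psi_1$ by $\omega_m(p)+\omega_m(q)+\kappa\delta_\kappa(p)+\kappa\delta_\kappa(q)$.
Since $\psi_1$ concentrates at $|p|=|q|=k_0$, we may replace both shifts by
$\delta^\can(k_0)$, with an error $o(\kappa)$.

A vertex of the second kind is bounded by $\lo$ as a bilinear map from the fibers
over $p$ and $q$ to the fiber over $k$. Indeed, fix the spectator momenta and apply
the Cauchy--Schwarz inequality in the relative incoming momenta of each factor.
Integrating over $p$ then costs only the $L^1$ norm in \eqref{psi}. So all these
terms except $\ep\cH_-\psi_1$ are $O(\ep^3\lo)$. In particular, the direct
interaction between the two rotons does not contribute. We obtain
\[
(\cH-z)(\cD\otimes\cD)\psi_1
=-\ep(\cD\otimes\cD)\chi\cH_+e_k+\ep\cH_-\psi_1+o(\kappa).
\]

{\em The other terms.} We have
\begin{align*}
(\cH-z)e_k&=\big(\omega_m(k)-z+\kappa a_0(k)\big)e_k+\ep\cH_+e_k
+\ep^2\cH_{++}e_k+O(\ep^3\lo),\\
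(\cH-z)\psi_2&=-\ep(1-\chi)\cH_+e_k+\ep\cH_-\psi_2+\ep\cH_+\psi_2+O(\ep^3\lo).
\end{align*}
In the sum of the last three identities, the terms of order $\ep$ and degree two
cancel. The terms of degree three add up to $\ep^2\varrho$, where
\[
\varrho=\cH_{++}e_k-(T_1\otimes1+1\otimes T_1)\chi\cH_+e_k+\ep^{-1}\cH_+\psi_2 .
\]
As in Lemma \ref{lem:dress}, $|\varrho|\le\lo\varsigma$. We choose
$\psi_3=-(\cH_0-z)^{-1}\varrho$ and claim that $\|\psi_3\|\le\lo$. Where two momenta
are small, this is the estimate of Lemma \ref{lem:dress}. In the region of
\eqref{thr} it follows from \eqref{elem} and
\[
\int_{|q|\le1}\int_{\rr^2}\frac{\d x\,\d q}{(|q|+\kappa)^2(|x|^2+|q|+\kappa)^2}
\lesssim\log\frac1\kappa .
\]
Elsewhere the denominator is bounded below. Thus
$(\cH-z)\ep^2\psi_3=-\ep^2\varrho+O(\ep^3\lo)$.

Up to $o(\kappa)$, only the component of degree one remains. It equals
$(\omega_m(k)-z+\kappa a_0(k))e_k+\ep\cH_-\psi$. By Lemma \ref{lem:log} and
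\eqref{kt}, its coefficient is $\kappa g(t-\zeta+\log(-\zeta))+o(\kappa)$.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}
Fix $\zeta$ with $\operatorname{Im}\zeta>0$. For Theorem \ref{thm:line} let
\[
h=f_k,\qquad z=\omega(k)+\kappa\zeta,\qquad \lambda=\delta^\can(k)-\zeta,
\qquad K(p)=\cD e_p .
\]
For Theorem \ref{thm:end} let $h=f_{k_t}$ and $\lambda=g(t-\zeta+\log(-\zeta))$, and
take $z$ and $K(p)$ from Lemma \ref{lem:pair}. In both cases let $K$ be the kernel
with the fibers $\hat h(p)K(p)$. By Lemmas \ref{lem:dress} and \ref{lem:pair},
\begin{equation}\label{quasi}
K_1=h,\qquad\|K\|_2\lesssim1,\qquad\|(\cH-z)K-\kappa\lambda h\|_2=o(\kappa).
\end{equation}

We check that $\nn K\preceq1$. The kernel $K$ is obtained from $h$ by applying
vertices, the multiplier $\chi$, and resolvents. The number of these operations does
not depend on $\gamma$. Vertices are bounded by (H3). Each resolvent has a spectral
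parameter with imaginary part $\gtrsim\kappa$. So it is a time integral, with weight
at most $\e^{-c\kappa s}$, of products of multipliers $\e^{\pm\i s\omega_m}$
evaluated at momenta or at their sums. On bounded sets $|\partial\omega_m|\lesssim1$
and $|\partial^2\omega_m|\lesssim|k|^{-1}$, uniformly in $m$. Therefore, for any cutoff
$\eta'$,
\[
\|\eta'\e^{\pm\i s\omega_m}\|_1\lesssim
\|\eta'\e^{\pm\i s\omega_m}\|_{H^2(\rr^3,\d k)}\lesssim(1+s)^2 .
\]
This gives $\nn K+\nn{\cH K}\preceq1$.

The exponents hidden in $\preceq$ do not depend on $\gamma$. We now fix $\gamma$ so
large that, for these kernels, all errors in Theorem \ref{thm:eff} which contain a
power of $m$ are at most $\kappa^{10}$. By \eqref{intert}, \eqref{gram} and
\eqref{quasi},
\[
(\sL-z)F_K=\kappa\lambda F_h+r_1+r_2,\qquad
\|r_1\|=o(\kappa),\qquad\|(1+\sL)^{-1}r_2\|\le\kappa^{10}.
\]
We have $\|(1+\sL)(\sL-z)^{-1}\|\lesssim1/\kappa$ and $\|F_h\|\lesssim1$. Using
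\eqref{gram} once more,
\begin{equation}\label{stj}
\kappa\lambda\,\big(F_h\big|(\sL-z)^{-1}F_h\big)=(F_h|F_K)+o(1)=\sigma+o(1),
\end{equation}
where $\sigma=\sigma(k)$, respectively $\sigma=\sigma(k_c)$. Here $o(1)$ refers to
the limit $L\to\infty$ followed by $\kappa\to0$.

Rescale the spectral measure of $F_h$ as in the respective theorem and divide it by
$\sigma$. By \eqref{stj} its Stieltjes transform converges to
\[
\frac1{\delta^\can(k)-\zeta},\qquad\text{respectively}\qquad
\frac1{t-\zeta+\log(-\zeta)} .
\]
Hence the measures converge vaguely. The first limit is the point mass at
$\delta^\can(k)$. The second transform behaves as $-1/\zeta$ at infinity and tends
to zero at $\zeta=0$. Its only pole is $\zeta=-x_t$, with mass $x_t/(1+x_t)$. For
$x>0$ its boundary value is $(t-x+\log x-\i\pi)^{-1}$. Stieltjes inversion gives the
probability measure in \eqref{law}.

The rescaled test functions are supported at energies bounded away from zero. By
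\eqref{lin} we may therefore replace $F_h$ by $\phi(h)$. This proves Theorems
\ref{thm:line} and \ref{thm:end}.\qed

\appendix
\section{Potentials with a two-roton threshold}\label{app}

Let $\hat v(k)=\lambda\,\e^{-1/(1-|k|^2)}$ for $|k|<1$, and $\hat v(k)=0$ otherwise.
Assumption \ref{ass:v} is clear. We check Assumption \ref{ass:rot} for large
$\lambda$.

There is $k_1<1$, independent of $\lambda$, such that $k^2\hat v(k)$ is convex and
nonincreasing on $[k_1,\infty[$. On this half-line $(\omega^2)''>0$. Moreover
$\omega(1)=\frac12$ and $\omega'(1)=1$. So for large $\lambda$ the function $\omega$
has there a unique minimum $k_0\in\,]k_1,1[$, which is nondegenerate. As
$\lambda\to\infty$ we have $k_0\to1$ and $\Delta\to\frac12$. Thus
$k_c=2\sqrt\Delta\to\sqrt2$ and $\omega'(k_c)=k_c$, while $\nu\to\infty$. This gives
b) and $k_0<k_c<2k_0$.

Call $q$ soft if $|q|\le k_1$, and hard otherwise. Soft momenta have
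$\omega(q)\ge c\sqrt\lambda|q|$, and hard ones have $\omega(q)\ge\Delta$. Consider a
decomposition of $k$, with $|k|=k_0$ or $|k|=k_c$, whose energy is at most
$\omega(k)$. Its soft momenta are $O(\lambda^{-1/2})$, so it contains a hard one. If
$|k|=k_0$, all other momenta must vanish. This proves a).

Let $|k|=k_c$. If two momenta are hard, both have length $k_0$ and the third
vanishes. If only one is hard, write it as $k-s$. Its energy is at least
$\omega(k)-k_c|s|$, which forces the soft momenta to vanish. This proves c).

Finally, $\sigma(k_c)=1$ and $\sigma(k_0)<1$. So \eqref{jk} gives
$j(k_c;k_0,k_0)>0$, which is d).

\begin{thebibliography}{99}
\bibitem{Ba} J. Barta, Sur la vibration fondamentale d'une membrane,
C. R. Acad. Sci. Paris 204 (1937), 472--473.
\bibitem{BCS} G. Basti, S. Cenatiempo, B. Schlein, A new second-order upper bound
for the ground state energy of dilute Bose gases, Forum Math. Sigma 9 (2021), e74.
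\bibitem{Be} S. T. Beliaev, Energy spectrum of a non-ideal Bose gas,
Sov. Phys. JETP 7 (1958), 299--307.
\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, Bogoliubov
theory in the Gross--Pitaevskii limit, Acta Math. 222 (2019), 219--335.
\bibitem{B47} N. N. Bogoliubov, On the theory of superfluidity,
J. Phys. (USSR) 11 (1947), 23--32.
\bibitem{BZ} N. N. Bogoliubov, D. N. Zubarev, The wave function of the lowest state
of a system of interacting Bose particles, Sov. Phys. JETP 1 (1955), 83--90.
\bibitem{BPS} L. Bo{\ss}mann, S. Petrat, R. Seiringer, Asymptotic expansion of
low-energy excitations for weakly interacting bosons, Forum Math. Sigma 9 (2021), e28.
\bibitem{CDZ} H. D. Cornean, J. Derezi\'nski, P. Zi\'n, On the infimum of the
energy-momentum spectrum of a homogeneous Bose gas, J. Math. Phys. 50 (2009), 062103.
\bibitem{DLN} J. Derezi\'nski, B. Li, M. Napi\'orkowski, Beliaev damping in Bose gas,
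J. Stat. Phys. 191 (2024), 110.
\bibitem{DN} J. Derezi\'nski, M. Napi\'orkowski, Excitation spectrum of interacting
bosons in the mean-field infinite-volume limit, Ann. Henri Poincar\'e 15 (2014),
2409--2439.
\bibitem{DP0} J. Derezi\'nski, L. Pettinari, Damping of phonons in Bose gas at low
temperatures, arXiv:2602.07701.
\bibitem{DP} J. Derezi\'nski, L. Pettinari, Phonon dispersion relation in weakly
coupled Bose gas beyond Bogoliubov approximation, arXiv:2610.27810.
\bibitem{Fe} E. Feenberg, Theory of Quantum Fluids, Academic Press, 1969.
\bibitem{FS} S. Fournais, J. P. Solovej, The energy of dilute Bose gases,
Ann. of Math. 192 (2020), 893--976.
\bibitem{Fr} K. O. Friedrichs, On the perturbation of continuous spectra,
Comm. Pure Appl. Math. 1 (1948), 361--406.
\bibitem{GS} A. Giuliani, R. Seiringer, The ground state energy of the weakly
interacting Bose gas at high density, J. Stat. Phys. 135 (2009), 915--934.
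\bibitem{G21} H. Godfrin et al., Dispersion relation of Landau elementary excitations
and thermodynamic properties of superfluid ${}^4$He, Phys. Rev. B 103 (2021), 104516.
\bibitem{LM} J. Lukkarinen, M. Marcozzi, Wick polynomials and time-evolution of
cumulants, J. Math. Phys. 57 (2016), 083301.
\bibitem{O1} OpenAI, Ground-state condensation in the dilute hard-sphere gas,
preprint (2026), github.com/openai/math.
\bibitem{O2} OpenAI, Quantum depletion for fixed bounded repulsive potentials,
preprint (2026), github.com/openai/math.
\bibitem{Pi} F. Pistolesi, Theory and data analysis for excitations in liquid
${}^4$He beyond the roton minimum, arXiv:cond-mat/9806040.
\bibitem{P59} L. P. Pitaevskii, Properties of the spectrum of elementary excitations
near the disintegration threshold of the excitations, Sov. Phys. JETP 9 (1959),
830--837.
\bibitem{S} R. Seiringer, The excitation spectrum for weakly interacting bosons,
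Commun. Math. Phys. 306 (2011), 565--578.
\bibitem{ZRS} A. Zawadowski, J. Ruvalds, J. Solana, Bound roton pairs in superfluid
helium, Phys. Rev. A 5 (1972), 399--421.
\end{thebibliography}

\end{document}
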